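\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\slp}{sl}
\DeclareMathOperator{\diag}{diag}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\TT}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
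\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\mm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\eps}{\varepsilon}
\newcommand{\rhobar}{\bar\rho}
\newcommand{\Af}{\mathbb A_F^f}
\newcommand{\br}[1]{[\![#1]\!]}

\title[$2$-adic modularity lifting without oddness]{On $2$-adic modularity lifting without the oddness hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a totally real Galois extension of $\QQ$. We show that every geometric lift with distinct Hodge--Tate weights of a modular mod $2$ representation of $G_F$ with non-solvable image is modular. The lift is not assumed to be odd, and there is no condition on the decomposition of $2$ in $F$ or on the residual representation above $2$. If $F$ is not Galois over $\QQ$ the same holds, except that oddness is still assumed for finitely many projective residual representations.
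\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $L$ is a sufficiently large finite extension of $\QQ_2$, with integers $\OO$, uniformizer $\varpi$ and residue field $k$. The Galois closure over $\QQ$ of a number field $F$ is denoted by $\tilde F$. Our main result is the following.

\begin{thm}\label{main}
Let $F$ be any totally real field and let
$$\rho:G_F\rightarrow \GL_2(\OO)$$
be continuous and unramified at almost all places. Assume that
\begin{itemize}
\item[(i)] the reduction $\rhobar$ is modular and its image is not solvable;
\item[(ii)] at each $v\mid 2$, $\rho$ is de Rham with distinct Hodge--Tate weights;
\item[(iii)] $\rhobar(G_{\tilde F})$ is not solvable, or else $\det\rho$ is totally odd.
\end{itemize}
Then $\rho$ is modular. In particular, $\det \rho$ is totally odd.
\end{thm}

If $F/\QQ$ is Galois, or more generally if $\tilde F/F$ is solvable, then (iii) follows from (i) and can be omitted. In general the projective image of $\rhobar$ is a simple group, so the first alternative in (iii) fails only if the field it cuts out lies inside $\tilde F$. For a given $F$ this happens for finitely many projective representations.

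The conclusion about the sign does not need residual modularity.

\begin{cor}\label{oddcor}
Let $F$ be totally real and let $\rho:G_F\to\GL_2(\OO)$ be continuous, unramified at almost all places, and de Rham with distinct Hodge--Tate weights above $2$. If $\rhobar(G_{\tilde F})$ is not solvable, then $\rho$ is totally odd and potentially modular.
\end{cor}

Pa\v{s}k\={u}nas \cite[Thm.~1.1]{Pas}, following Kisin \cite{KisFM}, deduced modularity from (i) and (ii) under three more assumptions: $2$ splits completely in $F$, $\det\rho$ is totally odd, and no $\rhobar|_{G_{F_v}}$ with $v\mid2$ has scalar semi-simplification. Tung \cite{Tung} removed the third. For $F=\QQ$ the preprint \cite{OAI} treats all odd $\rho$, whatever their reduction. For general $F$ and $p=2$ there are results in the potentially Barsotti--Tate and ordinary cases \cite{KW,Kis2,Tho2,All14,Tho26}. Lifts of any regular weight are constructed in \cite{EGPZ}, where their modularity is left open. Jiang \cite{Jia1,Jia2} has recently proved classicality theorems for de Rham eigensystems in the completed cohomology of Hilbert modular varieties. These offer another approach to the totally odd case of Theorem \ref{main}; we do not use them.

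All these results concern totally odd representations. When $p=2$ this is a real restriction even if $\rhobar$ is modular, since $\det\rhobar$ does not detect the sign. The Fontaine--Mazur conjecture predicts that oddness follows from (ii). Calegari \cite{Cal1,Cal2} proved this for $p>7$, under hypotheses on $\rhobar$, if $\rho$ is ordinary or $p$ splits completely. His method goes through the symmetric square of $\rho$, whose reduction is always reducible for $p=2$.

We do not obtain the whole conjecture in regular weight. Residual representations with solvable image are not treated, residual modularity is assumed in Theorem \ref{main}, and we have not been able to remove (iii) for all non-Galois fields.

\subsection{Outline of the paper}
We first prove the theorem for totally odd $\rho$. Given an arbitrary $\rho$, this and \cite{EGPZ} produce a modular lift $\rho'$ of $\rhobar$ on the same local components as $\rho$ at all finite places. The two lifts may lie on different components at the real places, but a CM field has no real places. So we restrict both to a CM field and prove a $2$-adic automorphy lifting theorem there. The idea of comparing an even representation with an odd one having the same local behaviour is due to Calegari \cite{Cal2}.

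\subsubsection{Local part}
The main result is Proposition \ref{approx}: on each component of the trianguline variety, the infimum of the slope is approached at points of weight two. It rests on the fact that trianguline representations with bounded parameters stay close to the reduced Emerton--Gee stack. We prove this by a uniform version of the Tate--Sen estimates of \cite{CC}. The use of the reduced stack as a source of finiteness is taken from \cite{EGPZ}.

\subsubsection{Global part}
We adapt the $2$-adic patching of Khare--Wintenberger \cite{KW} to completed homology, and form the patched eigenvariety of Breuil--Hellmann--Schraen \cite{BHS1}. A point of weight two is either potentially Barsotti--Tate, where \cite{Kis2} can be used, or has a companion point of smaller slope. Induction on the slope then shows that all components are automorphic. At one step we change the refinement, as Newton--Thorne do in \cite{NT}.

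Over the CM field we use the method of Calegari--Geraghty \cite{CG} in the form of \cite{ACC}, with the local-global compatibility of Caraiani--Newton \cite{CN} and Hevesi \cite{Hev}. Their genericity hypothesis is the source of (iii). For $p=2$ the method was used before by Allen--Khare--Thorne \cite{AKT}, for ordinary representations.

\subsubsection{Conventions}
The cyclotomic character $\eps$ has Hodge--Tate weight $1$, and uniformizers correspond to geometric Frobenius elements. We enlarge $L$ without comment, for instance to make components geometrically irreducible. A representation is \emph{automorphic} if it is attached to a regular algebraic cuspidal representation of $\GL_2$. Over a totally real field we say \emph{modular}; such representations come from Hilbert eigenforms and are totally odd. For representations which remain irreducible, automorphy goes up and down solvable extensions of totally real or CM fields \cite[Prop.~6.5.13]{ACC}.

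\section{Local part}

Let $K/\QQ_2$ be an extension of degree $d$ containing $\sqrt{-1}$, with uniformizer $\varpi_K$. Let $R$ be the ring of framed deformations with determinant $\eps$ of the trivial representation $G_K\to\GL_2(k)$, and let $\fX$ be its rigid generic fibre.

\subsection{The trianguline variety}
Let $\cT$ and $\cW$ be the rigid spaces of characters of $K^\times$ and $\OO_K^\times$. For a tuple of integers $m=(m_\tau)$, indexed by the embeddings $\tau:K\to L$, put $z^m=\prod_\tau\tau^{m_\tau}$. For $\delta\in\cT$ let
$$\slp(\delta)=v(\delta(\varpi_K))/v(\varpi_K),\qquad h_\tau(\delta)=2\wt_\tau(\delta)+1,$$
where $\wt_\tau(z^m)=m_\tau$. Thus $\slp(z^m)=\sum m_\tau$. If $J$ is a set of embeddings at which $h_\tau(\delta)$ is a positive integer, put $\delta_J=\delta\prod_{\tau\in J}\tau^{-h_\tau(\delta)}$.

Let $D(r)$ be the $(\varphi,\Gamma)$-module of $r\in\fX$ over the Robba ring $\cR$. We call $(r,\delta)$ \emph{saturated} if there is an exact sequence
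\begin{equation}\label{tri}
0\to\cR(\eps\delta)\to D(r)\to\cR(\delta^{-1})\to0.
\end{equation}
Then $\slp(\delta)\ge0$, as $D(r)$ is \'etale. We call $\delta$ \emph{regular} if neither $\eps\delta^2$ nor its inverse is $z^{-m}$ or $\eps z^m$ with all $m_\tau\ge0$. Let $X^\circ\subset\fX\times\cT$ be the set of saturated pairs with $\delta$ regular, and let $X$ be its Zariski closure. A point has \emph{weight two} if $\chi=\delta|_{\OO_K^\times}$ has finite order and $\chi^2\ne1$. If such a point is saturated, then $r$ is potentially crystalline with weights $(0,1)$ and inertial type $\chi\oplus\chi^{-1}$.

\begin{prop}\label{known}
\begin{itemize}
\item[(i)] $X$ is equidimensional of dimension $2d+3$. The subset $X^\circ$ is Zariski open, and is smooth over $\cW$.
\item[(ii)] If $(r,\delta)\in X$ then $\Hom(\cR(\eps\delta),D(r))\neq0$, and $(r,\delta_J)$ is saturated for some $J$.
\item[(iii)] A point of weight two lies on only one irreducible component of $X$.
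\end{itemize}
\end{prop}
\begin{proof}
Let $\mathfrak C$ be the space of lifts of the trivial character. Twisting is a finite \'etale map from $\fX\times\mathfrak C$ to the space of all framed deformations, being a base change of squaring on $\mathfrak C$. The usual trianguline variety pulls back to $X\times\mathfrak C$. So (i) follows from \cite[Thm.~2.6]{BHS1}, and (iii) from the normality proved in \cite[Rem.~3.7.9, Cor.~3.7.10]{BHS3}.

The non-vanishing in (ii) is a closed condition, by duality and the coherence of $H^2$ in families \cite[\S4.4]{KPX}. The image of a non-zero map has saturation $\cR(\eps\delta z^{-m})$ with $m_\tau\ge0$. By density the $\tau$-Sen weights of $r$ are $\wt_\tau(\eps\delta)$ and $\wt_\tau(\delta^{-1})$. Hence $m_\tau$ is $0$ or $h_\tau(\delta)$.
\end{proof}

\begin{lem}\label{irred}
If $(r,\delta)\in X^\circ$ and $\slp(\delta)>0$, then the representation is absolutely irreducible on a Zariski dense subset of the component through $(r,\delta)$.
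\end{lem}
\begin{proof}
Irreducibility is open, so one point suffices. By Proposition \ref{known} (i) we may move $(r,\delta)$ so that no $h_\tau(\delta)$ is an integer. Suppose that $r$ contains a character $\mu$. Its slope is $0$, so $\cR(\mu)$ is not the submodule in \eqref{tri}, and it injects into $\cR(\delta^{-1})$. Thus $\mu=\delta^{-1}z^m$ with some $m_\tau>0$. The Sen weights force $m_\tau=h_\tau(\delta)$, a contradiction.
\end{proof}

\subsection{Bounded families}
Let $\Gamma=\Gal(K(\mu_{2^\infty})/K)\cong\ZZ_2$, and let $\Gamma_n$ be the kernel of $\eps$ modulo $2^n$. With coefficients in a finite extension $L'$ of $L$, the ring $\cR$ is a finite product of Robba rings over $L'$ in a variable $T$. Let $\cR^{\mathrm{int}}$ be the subring of series with integral coefficients, and $\cR^s$ the subring of series converging on $0<v(T)\le s$. Let $\cH_s$ be the completion of the total ring of fractions of $\cR^s$ for the Gauss norm with $|T|_s=2^{-s}$. It is a finite product of valued fields.

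Let $\xi$ be the usual element with $\varphi(\xi)=\xi^2$ and $\gamma(\xi)=\xi^{\eps(\gamma)}$. For small $s$ the map $\varphi:\cH_s\to\cH_{s/2}$ and the elements of $\Gamma$ are isometries, and
\begin{equation}\label{decomp}
\cH_{s/2^j}=\bigoplus_{i\bmod 2^j}\xi^i\varphi^j(\cH_s).
\end{equation}
The projections in \eqref{decomp} are bounded independently of $j$ and $L'$. Indeed, for $j=1$ the basis $1,T$ is orthogonal, and comparing it with $1,\xi$ gives a bound $2^{cs}$ with $c$ fixed. The product of these bounds for $s,s/2,s/4,\dots$ converges. The projection to the term $i=0$ is $\varphi^j\psi^j$.

\begin{lem}\label{basis}
Let $\Omega\subset\cT$ be an affinoid. There are integers $c$ and $n(1),n(2),\dots$ with the following property. For every saturated $(r,\delta)$ with $\delta\in\Omega$, and for $L'$ large enough, the \'etale $(\varphi,\Gamma)$-module of $r:G_K\to\GL_2(\OO_{L'}/2)$ has a basis in which
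\begin{itemize}
\item[(a)] the matrices of $\varphi$ and of all $\gamma\in\Gamma$, and their inverses, have poles of order at most $c$;
\item[(b)] the matrix of each $\gamma\in\Gamma_{n(m)}$ is $1$ modulo $T^m$.
\end{itemize}
\end{lem}
\begin{proof}
The letter $C$ denotes constants depending only on $K$ and $\Omega$.

\emph{Step 1: a common radius.} The cohomology of the family $\cR_\Omega(\eps\delta^2)$ is computed, compatibly with base change, by a bounded complex of finite projective modules \cite[Thms.~4.4.3, 4.4.5]{KPX}. A quasi-isomorphism from this complex to the Herr complex involves only finitely many series. So there is $s_0$, depending only on $\Omega$, such that every extension \eqref{tri} with $\delta\in\Omega$ has a model $D^{s_0}$ over $\cR^{s_0}$. Its two graded pieces are fibres of fixed families over $\Omega$, and we may assume that its determinant is $\cR^{s_0}(\eps)$. For $s\le s_0$ write $D^s$ and $D_s$ for its base changes to $\cR^s$ and $\cH_s$.

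\emph{Step 2: norms.} Let $\mathbf D\subset D(r)$ be the \'etale $\cR^{\mathrm{int}}$-lattice attached to $\OO_{L'}^2$. Since $\bar r$ is trivial, $\mathbf D$ has a basis $f_1,f_2$ whose reduction is fixed by $\varphi$. For small $s$ let $\|\cdot\|_s$ be the supremum norm in this basis. The matrix of $\varphi$, or of a given $\gamma$, lies in $\GL_2(\cR^{\mathrm{int}})$. So it and its inverse have norm $2^{O(s)}$ as $s\to0$, with an implied constant depending on $r$. It follows that
$$|x|_s=\lim_{j\to\infty}\|\varphi^jx\|_{s/2^j}$$
defines a $\Gamma$-invariant norm on $D_s$ for every $s\le s_0$. We have $|\varphi x|_{s/2}=|x|_s$, and $|f_i|_s\to1$ as $s\to0$. If $\omega$ is a $\varphi$-invariant generator of $\det\mathbf D$, then $|(x\wedge y)/\omega|_s\le|x|_s|y|_s$.

\emph{Step 3: a uniform bound for $\psi^j$.} On a rank one module over a valued field all norms are proportional, so operator norms do not depend on the choice. We apply this to each factor of $\cH_s$. By continuity of the action on $\cR_\Omega(\eps\delta^2)$, there is $n$ such that $\Gamma_n$ preserves the factors, $\eps(\Gamma_n)=1+2^n\ZZ_2$, and
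$$\|\gamma-1\|<|\xi-1|_{s_0}\quad\text{on }\cH_{s_0}(\eps\delta^2),\qquad\text{for all }\gamma\in\Gamma_n,\ \delta\in\Omega.$$
Put $s_1=s_0/2^n$. Fix $j\geq 0$, and put $s=s_1/2^j$ and $P=\varphi^j\psi^j$.

Decompose $\cH_s(\eps\delta^2)$ as in \eqref{decomp}, with $i$ taken modulo $2^{n+j}$. The kernel of $P$ is the sum of the terms with $a:=v_2(i)<j$, and $\Gamma$ permutes the terms with a given $a$. A generator $\gamma$ of $\Gamma_{n+j-a}$ acts on such a term by
$$\xi^i\varphi^{n+j}(x)\mapsto\xi^i\varphi^{n+j}(\xi^u\gamma x),\qquad u\in\ZZ_2^\times,$$
and $|\xi^u\gamma x-x|=|\xi-1|_{s_0}|x|$. Therefore
\begin{equation}\label{TS}
|y|\le C\sup_{\gamma\in\Gamma_n}|\gamma y-y|\qquad\text{for }y\in\cH_s(\eps\delta^2)\text{ with }Py=0.
\end{equation}

Give the two graded pieces of $D_s$ the subspace and quotient norms. Choose a linear splitting $\sigma$ of $D_s\to\cH_s(\delta^{-1})$ of norm at most $2$. Splittings form a torsor under $\cH_s(\eps\delta^2)$. Hence $\sigma=\sigma_0+y$, where $Py=0$ and $\sigma_0$ is the pull-back by $\varphi^j$ of a splitting of $D_{s_1}$. For $\gamma\in\Gamma_n$ we have
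$$\gamma y-y=(1-P)(\gamma\sigma-\sigma),\qquad \|\gamma\sigma-\sigma\|\le2.$$
By \eqref{TS}, $y$ has norm at most $C$, and so does $\sigma_0$. The splitting $\sigma_0$ commutes with $P$, and $P$ is uniformly bounded on the graded pieces. Thus $\|P\|\le C$ on $D_s$, that is,
\begin{equation}\label{psi}
|\psi^jx|_{s_1}\le C|x|_{s_1/2^j}.
\end{equation}
Replacing $n$ by $n+1$ gives the same estimate with $s_1/2$ in place of $s_1$.

\emph{Step 4: the basis.} Put $e_i=\psi^jf_i$, with $j$ large depending on $r$. Then $e_i$ lies in $\mathbf D\cap D^{s_1}$ and has the same reduction as $f_i$. By \eqref{psi},
\begin{equation}\label{ebound}
|e_i|_{s_1}\le C,\qquad |e_i|_{s_1/2}\le C.
\end{equation}
Scale $\omega$ so that $e_1\wedge e_2=g\omega$ with $g\equiv1\pmod{\varpi_{L'}}$. Then $g$ has finitely many zeros on $0<v(T)\le s_1$. Enlarge $L'$ to contain them.

Let $\alpha$ be a zero on one of the factors. After a change of basis in $\SL_2(\OO_{L'})$ on that factor, $e_1$ vanishes at $\alpha$. Multiply $e_1$ on that factor by $T/(T-\alpha)$. This series is a unit of $\cR^{\mathrm{int}}$ congruent to $1$, and all its Gauss norms are at most $1$. So the operation removes a zero of $g$ and preserves \eqref{ebound}. After finitely many steps $e_1,e_2$ is a basis of both $\mathbf D$ and $D^{s_1}$, and $|g|_s=1$ on each factor for all $s\le s_1$.

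By Cramer's rule and \eqref{ebound}, the matrices of $\varphi$ and $\gamma$ and their inverses have norm at most $C$, at $s_1/2$ and $s_1$ respectively. Their entries lie in $\cR^{\mathrm{int}}$. If $\sum a_iT^i$ has norm at most $C$ at $s$, then $|a_i|\le C2^{is}$. So $2$ divides $a_i$ for all $i$ below a uniform bound, which proves (a).

Choose $n'$, depending only on $\Omega$, so that a generator $\gamma_0$ of $\Gamma_{n'}$ satisfies $\|\gamma_0-1\|\le1/2$ on both graded pieces of $D_{s_1}$. As $\gamma_0$ is an isometry, $\|(\gamma_0-1)^2\|\le1/2$ on $D_{s_1}$. For $\gamma\in\Gamma_{n'+2l}$ we have $\gamma-1\in(2,\gamma_0-1)^{2l}$ in $\ZZ_2\br{\Gamma}$, so $\|\gamma-1\|\le2^{-l}$. Hence the matrix of $\gamma$ is within $C2^{-l}$ of the identity, and the same estimate on coefficients proves (b).
\end{proof}

Let $\cX$ be the stack of rank $2$ \'etale $(\varphi,\Gamma)$-modules of \cite{EG}, and let $I\subset R$ be the ideal defining the pull-back of $\cX_{\mathrm{red}}$. The stack $\cX_{\mathrm{red}}$ has dimension $d$ \cite[Thm.~6.5.1]{EG}. Its pull-back to the framed deformation space, which is versal \cite[Prop.~3.6.3]{EG}, therefore has dimension $d+4$. It is stable under unramified twists, so fixing the determinant gives
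\begin{equation}\label{dimI}
\dim R/I\le d+3.
\end{equation}
This bound also follows from \cite[\S3]{EGPZ}.

\begin{prop}\label{bounded}
Let $\Omega\subset\cT$ be an affinoid. There is $\lambda<1$ such that $|f(r)|\le\lambda$ for all $f\in I$ and all $(r,\delta)\in X$ with $\delta\in\Omega$.
\end{prop}
\begin{proof}
In Proposition \ref{known} (ii) we have $\delta_J=\delta z^{-m}$ with $m_\tau\ge0$ and $\sum m_\tau\le\slp(\delta)$. Replacing $\Omega$ by finitely many translates, we need only treat saturated pairs.

Let $B$ be the product, over all these pairs, of the rings $\OO_{L'}/2$. By Lemma \ref{basis} (a) the matrices found there combine to invertible matrices of Laurent series over $B$. By (b) the resulting action of $\Gamma$ is continuous. We obtain a morphism $\Spec B\to\cX$. As $\cX$ is limit preserving \cite[\S3.2]{EG}, it factors through an affine scheme of finite type over $\OO/2$. So the pull-back of $\cX_{\mathrm{red}}$ to $B$ is defined by an ideal whose $N$-th power vanishes, for some $N$. Projecting to each factor of $B$ gives $|f(r)|^N\le|2|$.
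\end{proof}

\subsection{Points of weight two}

\begin{prop}\label{approx}
Let $Z$ be an irreducible component of $X$, let $(r_0,\delta_0)\in Z$ and let $\theta>0$. Then $Z$ contains a point $(r,\delta)$ of weight two with $\slp(\delta)<\slp(\delta_0)+\theta$. If $r_0$ is absolutely irreducible, we may take $r$ to be absolutely irreducible.
\end{prop}
\begin{proof}
If $r_0$ is absolutely irreducible, choose $g_1,\dots,g_4\in G_K$ such that the element $b=\det(\tr r(g_ig_j))$ of $R$ is non-zero at $r_0$. Then $r$ is absolutely irreducible wherever $b\ne0$. Otherwise let $b=1$. Let $u$ be the function $\delta(\varpi_K)$ on $Z$, and put $\Phi=u^Nb$ with $N\geq1$. We have $|u|\le1$ and $|b|\le1$. Let $\lambda$ be the supremum of $|\Phi|$ on the points of $Z$ of weight two, with $\lambda=0$ if there are none.

We claim that $|\Phi|\le\lambda$ on $Z$. Granting this, there is a point of weight two with $|u^Nb|>\frac12|u^Nb|(r_0,\delta_0)$. For large $N$ it has the required properties.

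By \eqref{dimI} there are $f_1,\dots,f_{d+3}\in\mm_R$ which together with $I$ generate an $\mm_R$-primary ideal. Let $\cW^0$ be the component of $\cW$ to which $Z$ maps, and let $\mathbb U$ be the open unit disc. Then $\mathcal B=\mathbb U^{d+3}\times\cW^0$ is an open polydisc of dimension $2d+3$. Consider the map
$$\{\Phi\ne0\}\longrightarrow\mathcal B\times\mathbb A^1,\qquad (r,\delta)\mapsto\bigl((f_i(r))_i,\ \delta|_{\OO_K^\times},\ \Phi^{-1}\bigr).$$
Above an affinoid of the target $|u|$ is bounded below, so $\delta$ stays in an affinoid of $\cT$. By Proposition \ref{bounded} and the choice of the $f_i$, $r$ stays in an affinoid of $\fX$. As $\fX\times\cT$ is partially proper, the preimage is both affinoid and proper over the given affinoid. So the map is finite.

Since $\dim Z=\dim\mathcal B$, the image is a hypersurface. It misses $|t|<1$, where $t$ is the coordinate on $\mathbb A^1$. On the product of a closed polydisc in $\mathcal B$ with $\{|t|\le M\}$ its ideal is principal, with a generator $P_M$ equal to $1$ on $t=0$. For $M'>M$ the ratio $P_{M'}/P_M$ is a unit with constant term $1$, so its coefficient of $t^n$ has norm at most $M^{-n}$. Hence the $P_M$ converge as $M\to\infty$, and the limit is independent of choices. The hypersurface is therefore the zero locus of an entire series
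$$1+\sum_{n\ge1}a_nt^n,\qquad a_n\in\OO(\mathcal B).$$
By the theory of Newton polygons, the maximum of $|\Phi|$ above $x\in\mathcal B$ is $\sup_n|a_n(x)|^{1/n}$. In particular $|a_n|\le1$, so $a_n$ is a power series over $\OO$.

To prove the claim it remains to see that such a series $a$ has the same supremum on $\mathcal B$ as on the points whose weight $\chi$ has finite order with $\chi^2\ne1$. We may assume that its reduction $\bar a$ is non-zero. As coordinates on $\cW^0$ take $\chi(x_i)-1$, where the $x_i$ give a basis of $\OO_K^\times$ modulo torsion. For rapidly increasing $c_i$ we have $\bar a(Y^{2^{c_1}},Y^{2^{c_2}},\dots)\ne0$. By Weierstrass preparation, $|a(\zeta^{2^{c_1}}-1,\zeta^{2^{c_2}}-1,\dots)|$ tends to $1$ as the order of $\zeta\in\mu_{2^\infty}$ grows.
\end{proof}

\subsection{Potentially semi-stable components}\label{pstsec}
Fix a character $\eta:G_K\to\OO^\times$, a regular Hodge type and an inertial type. The locus $\fX'\subset\fX$ where $r\otimes\eta$ is potentially semi-stable of these types is Zariski closed, and equidimensional of dimension $d+3$ if it is non-empty \cite{Kispst}. Let $h_\tau>0$ be the difference of the two Hodge--Tate weights at $\tau$. We call the inertial type \emph{abelian} if it is a sum of two characters which extend to the Weil group.

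\begin{lem}\label{goodpoint}
Let $C$ be an irreducible component of $\fX'$, and suppose that the inertial type is abelian. There is $(r,\delta)\in X$ such that $C$ is the only component of $\fX'$ containing $r$, and such that $h_\tau(\delta)=h_\tau$ and $(r,\delta_{\{\tau\}})\notin X$ for every $\tau$. If the monodromy operator vanishes on $C$, we may take $(r,\delta)\in X^\circ$ with $\slp(\delta)>0$.
\end{lem}
\begin{proof}
Consider the moduli space of filtered $(\varphi,N)$-modules with descent data, with the given types and determinant. The following conditions define a dense open subset. First, either $N\neq0$, or the ratio of the two characters of the Weil group is different from $1$ and $|\cdot|^{\pm1}$; there are then one or two stable lines. Secondly, the Hodge lines are different from the stable lines. The completed local rings of the potentially semi-stable deformation space are formally smooth over this moduli space \cite[Prop.~3.3.1]{Kispst}. So we can choose $r$ on $C$, and on no other component, satisfying both conditions.

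Each stable line gives a saturated pair $(r,\delta)$. The second condition says that $h_\tau(\delta)=h_\tau$. The first implies that $\eps\delta^2$ is not of the form $z^m$. So $\cR(\eps\delta_{\{\tau\}})$ has no non-zero map to either end of \eqref{tri}, and $(r,\delta_{\{\tau\}})\notin X$. If $N=0$ then both pairs lie in $X^\circ$. Their slopes add up to $\sum h_\tau$, so one of them is positive.

If $N\ne0$ we must still show that $(r,\delta)\in X$. The cohomology groups of $\cR(\eps\delta^2)$ have dimensions $0,d+1,1$. On a small neighbourhood $\Omega$ of $\delta$, all of whose other points are regular, the cohomology is therefore computed by a complex $\OO_\Omega^{d+1}\to\OO_\Omega$ in degrees $1$ and $2$. Its cocycles form a subspace $V\subset\Omega\times\mathbb A^{d+1}$, which carries a family of extensions containing \eqref{tri}. Each component of $V$ has dimension at least $2d+1$, while the fibre above $\delta$ has dimension $d+1$. So points with regular parameter are dense in $V$. By \cite[Thm.~0.2]{KL}, near our point the family comes from a family of Galois representations. After shrinking and choosing a basis we get a map to $\fX\times\cT$ which sends a dense subset into $X^\circ$. Hence $(r,\delta)\in X$.
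\end{proof}

\section{Global part}

After a twist we may assume that $\det\rhobar=1$. By Dickson's classification a non-solvable image is then conjugate to the simple group $\SL_2(\FF_{2^a})$ with $a\ge2$. This image is not changed by solvable base change. Since $\eps\equiv1\pmod\varpi$, the trace pairing identifies $\ad\rhobar$ with its Tate dual.

\subsection{Auxiliary primes}
Let $E$ be a number field and let $\rhobar:G_{E,S}\to\GL_2(k)$ have image $\SL_2(\FF_{2^a})$ with $a\ge2$. Here $S$ is finite and contains the places above $2$ and $\infty$.

\begin{lem}\label{TW}
Let $E'/E$ be a finite Galois $2$-extension unramified outside $S$, and put $e=\dim_k\Hom(\Gal(E'/E),k)$. Let $q\ge h^1(G_{E,S},\ad\rhobar)$. There is a set $Q$ of $q$ places outside $S$, of degree one and with distinct residue characteristics, such that:
\begin{itemize}
\item[(i)] each $y\in Q$ splits in $E'$, and $\rhobar(\mathrm{Frob}_y)$ has distinct eigenvalues;
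\item[(ii)] the ring of all deformations of $\rhobar$ unramified outside $S\cup Q$, framed at every place of $S$, is topologically generated by $2q+e-1$ elements over the completed tensor product of the local framed deformation rings at $S$.
\end{itemize}
\end{lem}
\begin{proof}
We have $H^1(\SL_2(\FF_{2^a}),\ad)=0$ by \cite[Lem.~4.3]{KW}. So the classes in $H^1(G_{E,S},\ad\rhobar)$ which die over $E'(\rhobar)$ form the space $\Hom(\Gal(E'/E),k)$.

Let $c$ represent any other class, and choose $\sigma'\in G_{E'(\rhobar)}$ with $c(\sigma')\ne0$. The elements of $\SL_2(\FF_{2^a})$ with distinct eigenvalues span $M_2(k)$. So one of them, say $g$, has $\tr(gc(\sigma'))\ne0$. Choose $\sigma\in G_{E'}$ with $\rhobar(\sigma)=g$. Replacing $\sigma$ by $\sigma'\sigma$ if necessary, we get $\tr(gc(\sigma))\ne0$. This expression vanishes on coboundaries. By Chebotarev's theorem we can thus choose $Q$ satisfying (i) such that the classes which are trivial at all $y\in Q$ form a space of dimension $e$.

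This space is the dual Selmer group for the conditions which are zero at $S$ and unrestricted at $Q$. For $y\in Q$ we have $h^1(G_{E_y},\ad\rhobar)-h^0(G_{E_y},\ad\rhobar)=2$. The two global $H^0$ terms in the Greenberg--Wiles formula cancel. So the Selmer group has dimension $e+2q-\sum_{v\in S}h^0(G_{E_v},\ad\rhobar)$. The framings add $\sum_{v\in S}h^0(G_{E_v},\ad\rhobar)-1$ to the relative tangent space.
\end{proof}

Let $\alpha\neq\beta$ be the residual Hecke parameters at $y\in Q$. We shall use that cohomology with Iwahori level at $y$, localized at $\rhobar$ and at $U_y-\alpha$, is isomorphic to cohomology with maximal level at $y$, localized at $\rhobar$. The usual argument works for $p=2$. The two degeneracy maps followed by the two traces give a matrix of determinant $(\mathbf N(y)+1)^2-T_y^2S_y^{-1}$, which is a unit. On the complementary summand, the common kernel of the traces, we have $U_y^2=S_y$. That summand disappears on localization because $\alpha^2\ne\alpha\beta$.

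\subsection{Quaternionic modular forms}\label{quat}
Until the end of \S\ref{eigen} we make the following assumptions.
\begin{itemize}
\item $F$ is totally real of even degree, and $\sqrt{-1}\in F_v$ for all $v\mid2$.
\item $\Sigma$ is a set of finite places not above $2$, of even cardinality.
\item $\rhobar$ is modular with image $\SL_2(\FF_{2^a})$, $a\geq 2$. It is unramified at all finite places, and trivial at $\Sigma$ and above $2$.
\end{itemize}
Choose $v_1\notin\Sigma$ above a prime $\ell>3$ unramified in $F$, such that $\rhobar(\mathrm{Frob}_{v_1})$ has distinct eigenvalues. Let $S=\Sigma\cup\{v_1\}\cup\{v\mid2\infty\}$.

For $v\in S$ let $R_v$ be the framed deformation ring with determinant $\eps$. For $v\in\Sigma$ we replace it by the reduced $\OO$-flat quotient parameterizing extensions of $1$ by $\eps$. For $v\nmid2$ the ring $R_v[1/2]$ is regular, of dimension $3$ if $v$ is finite and $2$ if $v$ is infinite, and it is a domain unless $v=v_1$; see \cite[\S3.2]{Pas}. Let $R_{\mathrm{loc}}$ be the completed tensor product of the $R_v$. Let $R_F$ be the ring of deformations with determinant $\eps$, unramified outside $S$, which satisfy these local conditions.

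Let $D$ be the quaternion algebra ramified exactly at $\Sigma$ and the infinite places. Let $U=\prod_{v\nmid2\infty}U_v$, where $U_v=D_v^\times$ for $v\in\Sigma$, $U_{v_1}$ is the group of matrices which are upper triangular unipotent modulo $v_1$, and $U_v=\GL_2(\OO_{F_v})$ otherwise. Put $G=\prod_{v\mid2}\PGL_2(F_v)$, and let $\cI\subset G$ be the image of the product of the pro-$2$ Iwahori subgroups. Let
$$M_0=\OO\br{D^\times\backslash(D\otimes\Af)^\times/U(\Af)^\times}_\mm,$$
where $\mm$ is the maximal ideal of the Hecke algebra attached to $\rhobar$. It carries commuting actions of $G$ and $R_F$.

There is no isotropy at level $U\cI$, by the argument of \cite[Lem.~3.2]{Pas}. If $\gamma\in D^\times$ fixes a point, then $\gamma^2/\mathrm{Nrd}(\gamma)$ is a root of unity. The level at $v_1$ makes its order a power of $\ell$. As $[F(\mu_\ell):F]>2$ it equals $1$, and so $\gamma\in F^\times$.

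\subsection{Patching}
The numerical input below is that of \cite[\S5]{KW}. In place of the group actions used there, we let the central character vary away from $S$.

Let $\zeta$ be a root of unity of maximal $2$-power order with $\zeta+\zeta^{-1}\in F$, and put $b=2+\zeta+\zeta^{-1}$. This is a totally positive $S$-unit. It is a square in $F(\mu_{2^\infty})$ but not in $F$. Put $F_n=F(\mu_{2^{n+1}},b^{1/2^n})$. Every quadratic subextension of $F_n/F$ lies in $F(\mu_{2^\infty})$. Otherwise $F(\mu_{2^\infty},b^{1/4})$ would be abelian over $F$, whereas $F(b^{1/4})/F$ is not normal. Thus $e\le2$ in Lemma \ref{TW} for $E'=F_n$. Fix a large $q$ and let $Q_n$ be the resulting set of places.

Let $U_n\subset U$ be the subgroup which is upper triangular unipotent modulo each $y\in Q_n$. Let $Z_S$ be the product of the $F_v^\times$ for the finite $v\in S$, and put
\begin{align*}
Y_n&=D^\times\backslash(D\otimes\Af)^\times/U_nZ_S,\\
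\mathrm{Cl}_n&=(\Af)^\times/F^\times Z_S(U_n\cap(\Af)^\times).
\end{align*}
The group $H_n=\mathrm{Cl}_n\times\prod_{y\in Q_n}k(y)^\times$ acts on $Y_n$ through the centre and the matrices $\diag(x,1)$. As there is no isotropy, $H_n\times\cI$ acts freely.

The group $\mathrm{Cl}_n$ contains the cokernel of $\OO_{F,S}^\times\to\prod_yk(y)^\times$. The space $\OO_{F,S}^\times\otimes\FF_2$ has dimension $|S|$. The elements $-1$ and $b$ are independent in it, and are $2^n$-th powers in each $k(y)$. Hence $\mathrm{Cl}_n$ surjects onto $(\ZZ/2^n)^{q+2-|S|}$, and $H_n$ has a quotient $\Delta_n\cong(\ZZ/2^n)^{2q+2-|S|}$.

Let $M_n$ be the localization of $\OO\br{Y_n}\otimes_{\OO[H_n]}\OO[\Delta_n]$ at $\mm$ and at a chosen eigenvalue of each $U_y$. It is finite free over $\OO[\Delta_n]\br{\cI}$, and its $\Delta_n$-coinvariants are $M_0$. The deformation ring for $S\cup Q_n$ acts on $M_n$, and the local conditions at $S$, including the one on the determinant, hold for this action. The group $H_n$ acts through this ring, via the determinant and the inertial characters at $Q_n$. Making these characters trivial gives back $R_F$.

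Now add the $4|S|-1$ framing variables and patch as in \cite[\S2]{CEG}. Put
$$R_\infty=R_{\mathrm{loc}}\br{x_1,\dots,x_{2q+1}},\qquad S_\infty=\OO\br{z_1,\dots,z_{2q+3|S|+1}},$$
and let $\fa=(z_i)$. We obtain a map $S_\infty\to R_\infty$, a surjection $R_\infty/\fa\to R_F$, and an $R_\infty$-module $M_\infty$ with a commuting action of $G$, such that
\begin{itemize}
\item[(P1)] $M_\infty$ is finite free over $S_\infty\br{\cI}$, and $M_\infty/\fa=M_0$.
\end{itemize}
The generic fibre of $R_\infty$ is $\fX_\infty=\prod_{v\mid2}\fX_v\times\fY$, with $\fY$ smooth. We write $r_v$ for the component at $v$ of a point $y\in\fX_\infty$. Let $\Pi=\Hom_\OO^{\mathrm{cont}}(M_\infty,L)$, and let $\Pi[y]$ be its eigenspace at $y$.

Let $\eta:G_F\to\OO^\times$ be a character whose square is de Rham of weight $w$. Let $h=(h_\tau)_{\tau:F\to L}$ be positive integers congruent to $w+1$ modulo $2$. A \emph{component of weight $h$} is a product $\prod_vC_v\times Y$, where $C_v$ is a component of a locus as in \S\ref{pstsec} for $\eta$ and $h$, and $Y$ is a component of $\fY$. Its dimension is $3|S|+2q+1=\dim S_\infty[1/2]$. We call it \emph{automorphic} if it contains a point $\rho_0$ of $R_F$ such that $\rho_0\otimes\eta$ is modular.

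A \emph{type of weight $h$} is a finite-dimensional continuous representation $\sigma$ of an open subgroup $H\subset\prod_v\PGL_2(\OO_{F_v})$ whose derivative is a multiple of $\bigotimes_\tau\mathrm{Sym}^{h_\tau-1}$. Put $M_\infty(\sigma)=M_\infty\otimes_{\OO\br H}\sigma$. This is finite projective over $S_\infty[1/2]$, and its fibre at $y$ is dual to $\Hom_H(\sigma,\Pi[y])$. At finite level, the forms of type $\sigma$ become classical after twisting by $\eta$. So local-global compatibility gives the next two properties, as in \cite[Lem.~4.17]{CEG}.
\begin{itemize}
\item[(P2)] $M_\infty(\sigma)$ is supported on finitely many components of weight $h$.
\item[(P3)] Suppose that $\eta=1$ and that $\sigma$ is the product of an algebraic representation and the principal series types attached to characters $\chi_v\oplus\chi_v^{-1}$ of inertia with $\chi_v^2\neq1$. Then the Hecke operators above $2$ act on $M_\infty(\sigma)$ through the Frobenius eigenvalues of the universal Weil--Deligne representations, as prescribed by the local Langlands correspondence.
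\end{itemize}

\begin{lem}\label{support}
\begin{itemize}
\item[(i)] If $\Pi[y]$ contains a type of weight $h$, then $y$ lies on an automorphic component of weight $h$.
\item[(ii)] An automorphic component lies in the support of $M_\infty(\sigma)$, for any type $\sigma$ contained in the form which makes it automorphic. For every point $\rho_0$ of $R_F$ on it, $\rho_0\otimes\eta$ is modular.
\end{itemize}
\end{lem}
\begin{proof}
By (P2) and the equality of dimensions, the support of $M_\infty(\sigma)$ is a union of components of weight $h$. Each is finite and surjective over $S_\infty[1/2]$. So it has a point above $\fa$, which comes from a classical form by (P1). This proves (i).

A modular point of $R_F$ is Steinberg at $\Sigma$, so it occurs in $M_0$ by the Jacquet--Langlands correspondence. Its Weil--Deligne representations are generic, so it is a smooth point of the potentially semi-stable locus \cite[Thm.~1.2.7]{All16}. The unique component through it therefore lies in the support. The last assertion follows from (P1).
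\end{proof}

\subsection{Small weights}
Let $X_\infty=\prod_{v\mid2}X_v\times\fY$, where $X_v$ is the trianguline variety for $F_v$. We write its points as $(y,\delta)$, with $\delta=(\delta_v)$ and $\slp(\delta)=\sum_v\slp(\delta_v)$. A point is saturated, or of weight two, if this holds at every $v\mid2$. It is \emph{irreducible} if every $r_v$ is absolutely irreducible.

We use two known results, for a mod $2$ representation $\rhobar$ with non-solvable image over any totally real field.
\begin{itemize}
\item[(A)] \cite[Thm.~1.1.1]{EGPZ} Fix a totally odd de Rham lift of $\det\rhobar$, and a finite set of finite places containing the places above $2$ and the ramified places. At each of them choose a component of the generic fibre of the framed deformation ring with that determinant, taking a potentially semi-stable ring of regular weight above $2$. Then $\rhobar$ has a lift with that determinant which lies on these components and is unramified elsewhere.
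\item[(B)] \cite[Thm.~3.3.5]{Kis2} If $\rhobar$ is modular, then so is every finitely ramified lift with determinant $\eps$ which at each $v\mid2$ is potentially Barsotti--Tate and not potentially ordinary.
\end{itemize}

\begin{lem}\label{small}
If $(y,\delta)\in X_\infty$ is irreducible, saturated and of weight two, then $y$ lies on an automorphic component with $\eta=1$ and all $h_\tau=1$.
\end{lem}
\begin{proof}
Let $\prod C_v\times Y$ be a potentially Barsotti--Tate component through $y$. A potentially ordinary representation is reducible, so $r_v$ is not potentially ordinary. The two Frobenius eigenvalues, normalized to have non-negative slope, are power-bounded functions on $C_v$. They lie in the normalization of the corresponding quotient of $R_v$, which is a local ring. They are not units at $r_v$, so no point of $C_v$ is potentially ordinary. Now apply (A) and (B).
\end{proof}

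\subsection{The patched eigenvariety}\label{eigen}
Let $N_0\subset\cI$ be the upper unipotent subgroup. For $x\in\prod_v(\OO_{F_v}\setminus\{0\})$ let $U_x=\sum_{n\in N_0/xN_0}n\diag(x,1)$, acting on $\Pi^{N_0}$. Let $\cE$ be the set of pairs $(y,\delta)$ such that $\Pi[y]^{N_0}$ contains a non-zero locally analytic vector on which each $U_x$ acts by $\delta(x)$. As $\|U_x\|\le1$, slopes on $\cE$ are non-negative.

\begin{prop}\label{eigenprop}
\begin{itemize}
\item[(i)] Let $(y,\delta)\in\cE$, with all $h_\tau(\delta)$ positive integers. If no $(y,\delta_{\{\tau\}})$ lies in $\cE$, then $\Pi[y]$ contains a type of weight $h(\delta)$.
\item[(ii)] If $\delta_J$ is defined and $(y,\delta_J)\in\cE$, then $(y,\delta)\in\cE$.
\item[(iii)] $\cE$ is a union of irreducible components of $X_\infty$.
\item[(iv)] Let $(y,\delta)$ be saturated of weight two. If $y$ lies on an automorphic component with $\eta=1$, then $(y,\delta)\in\cE$.
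\end{itemize}
\end{prop}
\begin{proof}
Parts (ii) and (iii) are \cite[Thm.~5.5]{BHS2} and \cite[Thm.~3.21]{BHS1}. Those papers construct $M_\infty$ from unitary groups with $p>2$, but the proofs need only (P1)--(P3). We recall them.

Let $\mathfrak u_\tau$ be the lowering operator at $\tau$ in the Lie algebra. The operator $\mathfrak u_\tau^{h_\tau(\delta)}$ sends $N_0$-invariant eigenvectors for $\delta$ to $N_0$-invariant eigenvectors for $\delta_{\{\tau\}}$. In (i) all these operators kill the given eigenvector, so it generates a finite-dimensional representation of the Lie algebra. This proves (i).

Fix the point of $S_\infty[1/2]$ below $y$. By (P1), the corresponding eigenspace of $\Pi$ is a finite sum of copies of the space of continuous functions on $\cI$. By the Iwahori decomposition, its locally analytic $N_0$-invariant vectors of a given weight form a finite sum of copies of the space of locally analytic functions on the lower unipotent subgroup of $\cI$. On this space $\mathfrak u_\tau^{h_\tau(\delta)}$ is an iterated partial derivative, hence surjective. The operator $U_2$ is compact, so the map remains surjective on the finite-dimensional generalized eigenspaces for non-zero eigenvalues. It commutes with $R_\infty$, and (ii) follows by induction on $|J|$.

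The same description holds in families over $S_\infty$ and weight space. By \cite[\S3.3]{BHS1} it implies that $\cE$ is a closed analytic subset, equidimensional of dimension $\dim S_\infty[1/2]+[F:\QQ]=\dim X_\infty$, and that each component has Zariski open image in weight space. Consequently the following points are Zariski dense in $\cE$: $\delta$ is locally algebraic, the smooth part of each $\delta_v^2$ is ramified, and $h_\tau(\delta)>\slp(\delta)$ for all $\tau$. At such a point each $\delta_{\{\tau\}}$ has negative slope, so the eigenvector is locally algebraic by the proof of (i). By (P3), $r_v$ is potentially crystalline and receives a non-zero map from $\cR(\eps\delta_v)$. The image is saturated, again by the bound on the slope. So these points lie in $X_\infty$, and (iii) follows.

In (iv), Lemma \ref{support} (ii) shows that $y$ lies in the support of $M_\infty(\sigma)$, where $\sigma$ is the principal series type of $(r_v)$. By (P3) the operators $U_x$ act on the resulting smooth vectors by $\delta$.
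\end{proof}

\begin{thm}\label{allcomp}
We have $\cE=X_\infty$, and every component of weight $h$ with abelian inertial types is automorphic.
\end{thm}
\begin{proof}
\emph{Step 1.} We show that every irreducible point $(y_0,\delta_0)$ lies in $\cE$, by induction on $\lfloor2\slp(\delta_0)\rfloor$. Let $Z$ be a component of $X_\infty$ through it. Applying Proposition \ref{approx} at each $v\mid2$, we find an irreducible $(y,\delta)\in Z$ of weight two with $\slp(\delta)<\slp(\delta_0)+\frac12$.

If $(y,\delta)$ is saturated, it lies in $\cE$ by Lemma \ref{small} and Proposition \ref{eigenprop} (iv). Otherwise $(y,\delta_J)$ is saturated for some non-empty $J$. Its parameter is regular, so it is an irreducible point of $X_\infty$, and
$$0\le\slp(\delta_J)\le\slp(\delta)-1<\slp(\delta_0)-\tfrac12.$$
By induction it lies in $\cE$, and then so does $(y,\delta)$ by Proposition \ref{eigenprop} (ii). In both cases $Z\subset\cE$, by Propositions \ref{known} (iii) and \ref{eigenprop} (iii).

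\emph{Step 2.} Take a component of weight $h$ with abelian inertial types, on which the monodromy operators vanish. Choose $(y,\delta)$ by applying Lemma \ref{goodpoint} at each $v$, with every $\slp(\delta_v)>0$. It lies in $\cE$ by Lemma \ref{irred} and Step 1. No $(y,\delta_{\{\tau\}})$ lies in $X_\infty$, so none lies in $\cE$. By Proposition \ref{eigenprop} (i) and Lemma \ref{support} (i), the unique component of weight $h$ through $y$ is automorphic.

\emph{Step 3.} By Step 2, Lemma \ref{small} holds without the assumption of irreducibility. So the induction of Step 1 applies to all points, and $\cE=X_\infty$. Now the point supplied by Lemma \ref{goodpoint} lies in $\cE$ whatever the monodromy, and we conclude as in Step 2.
\end{proof}

\begin{cor}\label{oddcase}
Theorem \ref{main} holds if $\det\rho$ is totally odd.
\end{cor}
\begin{proof}
The character $\eps^{-1}\det\rho$ is totally even. The obstruction to its being a square is a $2$-torsion Brauer class which is trivial at infinity, so it dies over a totally real quadratic extension. Thus we may assume that $\rho=\rho_0\otimes\eta$, with $\det\rho_0=\eps$ and $\eta^2$ de Rham. After a further solvable totally real base change, $\rho$ is semi-stable above $2$, the assumptions of \S\ref{quat} hold for $\rhobar_0$, and $\rho_0$ is a point of $R_F$. Here $\Sigma$ is the set of places not above $2$ at which $\rho_0$ ramifies. Now apply Theorem \ref{allcomp} and Lemma \ref{support} (ii).
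\end{proof}

\subsection{Lifting over CM fields}
Let $E$ be a CM field containing
$$E_0=\QQ(\sqrt{-1},\sqrt{-7},\sqrt{17},\sqrt{41},\sqrt{73}).$$
Let $E^+$ be its maximal totally real subfield, and put $f=[E^+:\QQ]$ and $l_0=2f-1$. The choice of $E_0$ has three consequences. The extensions $E(\mu_{2^n})/E$ are cyclic. The prime $2$ splits in the imaginary quadratic subfield $\QQ(\sqrt{-7})$. Finally, each place of $E^+$ above $2$ has local degree at most $f/8$.

Recall from \cite[Def.~4.3.1]{ACC} that $\rhobar:G_E\to\GL_2(k)$ is \emph{decomposed generic} if there is an odd prime $\ell$, totally split in $E$, such that at each place above $\ell$ it is unramified and the ratio of the Frobenius eigenvalues is not $\ell^{\pm1}$. In characteristic $2$ this just asks for distinct eigenvalues.

\begin{lem}\label{generic}
If $\rhobar(G_{\tilde E})=\SL_2(\FF_{2^a})$ with $a\ge2$, then $\rhobar$ is decomposed generic.
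\end{lem}
\begin{proof}
Let $E''$ be the Galois closure of $\tilde E(\rhobar)$ over $\QQ$. Then $\Gal(E''/\tilde E)$ is a power of the simple group $\SL_2(\FF_{2^a})$, and each $G_\QQ$-conjugate of $\rhobar|_{G_{\tilde E}}$ factors through the projection to one factor, on which it is faithful. Take a prime whose Frobenius lies in this group and has order $3$ in every factor.
\end{proof}

Let $S$ be the set of places of $E$ above a finite set of places of $\QQ$ which contains $2$, $3$, $\infty$ and the primes ramified in $E$. Let $S_f$ be the set of finite places in $S$. Let $U=\prod U_w$ be a neat level for $\GL_2/E$ which is Iwahori above $2$ and maximal outside $S$. Let $X_U$ be the locally symmetric space, and $\mathcal V_\lambda$ the integral local system of an algebraic weight $\lambda$, as in \cite[\S2]{ACC}. For $Q$ as in Lemma \ref{TW}, let $U_1(Q)\subset U_0(Q)\subset U$ be the usual subgroups. Their quotient $\Delta_Q$ is the maximal $2$-quotient of $\prod_{y\in Q}(k(y)^\times\times k(y)^\times)$.

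We quote the following results. In them $\mm$ is a maximal ideal of the Hecke algebra whose Galois representation is absolutely irreducible and decomposed generic.
\begin{itemize}
\item[(C)] \cite[Thm.~2.4.10]{ACC} The groups $H^*(X_U,\mathcal V_\lambda)_\mm[1/2]$ are concentrated in $l_0+1$ consecutive degrees. The eigensystems in them are those of the regular algebraic cuspidal representations of weight $\lambda$ and level $U$ belonging to $\mm$.
\item[(D)] Let $\TT_Q$ be the algebra generated on $H^*(X_{U_1(Q)},\mathcal V_\lambda)_\mm$ by the Hecke operators outside $S\cup Q$ and the torus operators at $Q$. There is an ideal $J_Q$ with $J_Q^N=0$, where $N$ depends only on $E$, and a representation $G_{E,S\cup Q}\to\GL_2(\TT_Q/J_Q)$ with the following properties. Its characteristic polynomials on Frobenius elements outside $S\cup Q$, and on the Weil groups at $Q$, are given by these operators. At each $w\mid2$ it factors through the semi-stable deformation ring of weight $\lambda$.
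\end{itemize}
The assertions of (D) away from $2$ are \cite[Thms.~2.3.7, 3.1.1]{ACC}, which build on \cite{Sch}. The assertion at $w\mid2$ is the main theorem of \cite{Hev}, which extends the crystalline case \cite[Thm.~4.2.15]{CN}. One applies it to the trivial and Steinberg types, which filter the representation induced from the Iwahori subgroup. Besides the conditions on $\mm$ and $S$, it requires that $2$ split in an imaginary quadratic subfield, and that after removing two places of $E^+$ above $2$ the remaining local degrees add up to at least $f/2$. Both hold for $E$.

For $w\in S$ let $R_w$ be the framed deformation ring of $\rhobar|_{G_{E_w}}$, with no condition on the determinant. For $w\mid2$ we replace it by its semi-stable quotient of weight $\lambda$.

\begin{thm}\label{CM}
Let $\rho_1,\rho_2:G_{E,S}\to\GL_2(\OO)$ have the same reduction $\rhobar$, with $\rhobar(G_E)=\rhobar(G_{\tilde E})=\SL_2(\FF_{2^a})$ and $a\ge2$. Assume that
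\begin{itemize}
\item[(i)] $\rho_1$ is attached to a regular algebraic cuspidal representation $\pi$ of weight $\lambda$, which is unramified outside $S$ and has Iwahori-fixed vectors above $2$;
\item[(ii)] for each $w\in S_f$, $\rho_1$ and $\rho_2$ lie on a common irreducible component of $\Spec R_w[1/2]$, and $\rho_1$ is a regular point of this scheme.
\end{itemize}
Then $\rho_2$ is automorphic.
\end{thm}
\begin{proof}
Choose $U$ with $\pi^U\ne0$, shrinking it above $3$ to make it neat. By Lemma \ref{generic}, (C) and (D) apply to the ideal $\mm$ attached to $\rhobar$.

Apply Lemma \ref{TW} with $E'=E(\mu_{2^n})$ to obtain sets $Q_n$ of a fixed size $q$. One dual Selmer class may survive, but $e\le1$ because $E'/E$ is cyclic. So the global deformation rings for $S\cup Q_n$, framed at $S$ and subject to the conditions $R_w$, are quotients of
$$R_\infty=\bigl(\widehat\otimes_{w\in S}R_w\bigr)\br{x_1,\dots,x_{2q}}.$$
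The relative dimension of $R_w$ over $\OO$ is $0$ if $w$ is infinite, $4$ if $w\nmid2\infty$ \cite{DHKM}, and $4+[E_w:\QQ_2]$ if $w\mid2$ \cite{Kispst}. Let $S_\infty$ be the power series ring over $\OO\br{\ZZ_2^{2q}}$ in $4|S|-1$ framing variables, with augmentation ideal $\fa$. As $|S|=|S_f|+f$,
\begin{equation}\label{count}
\dim R_\infty=1+4|S_f|+2f+2q=\dim S_\infty-l_0.
\end{equation}

Let $\cC_n$ be the $\OO$-dual of $R\Gamma(X_{U_1(Q_n)},\mathcal V_\lambda)$, localized at $\mm$ and at a chosen eigenvalue of each $U_y$. Let $\cC_0$ be the corresponding complex at level $U$. Then $\cC_n$ is perfect over $\OO[\Delta_{Q_n}]$, and its derived coinvariants are $\cC_0$ by the remark after Lemma \ref{TW}. By (D), the deformation ring for $S\cup Q_n$ surjects onto the Hecke algebra of $\cC_n$ modulo a nilpotent ideal of bounded exponent, compatibly with $\Delta_{Q_n}$.

These are the data for the patching construction of \cite[\S6.4]{ACC}, which is pure algebra and applies to any prime. It gives
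\begin{itemize}
\item a perfect complex $\cC_\infty$ over $S_\infty$ with $\cC_\infty\otimes^{\mathbf L}S_\infty/\fa\cong\cC_0$;
\item a commutative $S_\infty$-algebra $\TT_\infty\subset\End_{D(S_\infty)}(\cC_\infty)$;
\item a surjection of $S_\infty$-algebras from $R_\infty$ onto a quotient of $\TT_\infty$ by a nilpotent ideal, compatible with the Hecke action on $\cC_0$.
\end{itemize}
We regard $\Spec\TT_\infty$, which is the support of $H^*(\cC_\infty)$, as a closed subset of $\Spec R_\infty$. The representations $\rho_i$ define primes $\mathfrak p_i\supset\fa$ of $R_\infty$, and $\mathfrak p_1\in\Spec\TT_\infty$ by (i) and (C).

By (C), the localization of $\cC_\infty$ at $\fa$ is represented by a complex of finite free modules in $l_0+1$ consecutive degrees. By \eqref{count} its cohomology has codimension at least $l_0$. So by \cite[Lem.~6.2]{CG} the cohomology lies in one degree and has depth $\dim R_\infty-1$. Hence $\TT_{\infty,\mathfrak p_1}$ has the same dimension as $R_{\infty,\mathfrak p_1}$. The latter ring is regular by (ii). Therefore $\Spec\TT_\infty$ contains the unique component of $\Spec R_\infty$ through $\mathfrak p_1$. By (ii) this component contains $\mathfrak p_2$.

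Thus $H^*(\cC_\infty)_{\mathfrak p_2}\neq0$. Applying Nakayama's lemma to the generators of $\fa$ one at a time gives $H^*(\cC_0)_{\mathfrak p_2}\ne0$. So $\rho_2$ is automorphic by (C).
\end{proof}

\subsection{Modularity lifting}

\begin{proof}[Proof of Theorem \ref{main}]
By Corollary \ref{oddcase} we may assume that $\rhobar(G_{\tilde F})$ is not solvable. After a twist, $\rhobar(G_F)=\rhobar(G_{\tilde F})=\SL_2(\FF_{2^a})$. This persists over any solvable Galois extension $F'$ of $F$, because $\tilde F'/\tilde F$ is solvable. So we may assume that $\rho$ is semi-stable above $2$. Let $T$ be the set of finite places which divide $2$ or at which $\rho$ ramifies.

By weak approximation there is a character $\nu$ of order at most $2$, trivial on $G_{F_v}$ for $v\in T$, such that $\nu\det\rho$ is totally odd. After a further solvable totally real base change, $\nu$ is unramified at all finite places. Since $\nu\equiv1\pmod\varpi$, the character $\nu\det\rho$ lifts $\det\rhobar$. It agrees with $\det\rho$ at the places of $T$.

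For each $v\in T$ choose a component through $\rho|_{G_{F_v}}$ of the framed deformation space with this determinant, taking the semi-stable space if $v\mid2$. By (A) there is a lift $\rho'$ of $\rhobar$ with determinant $\nu\det\rho$ which lies on these components and is unramified at the other finite places. It is totally odd, hence modular by Corollary \ref{oddcase}.

Let $E=FE_0$, a CM field which is abelian over $F$. Let $S$ be large enough to contain the places above $T$. We apply Theorem \ref{CM} to $\rho_1=\rho'|_{G_E}$ and $\rho_2=\rho|_{G_E}$. Hypothesis (i) follows from solvable base change and local-global compatibility for Hilbert modular forms.

We check (ii). At a place above $T$, both representations lie in the image of the chosen component under restriction, which is irreducible. At the other places of $S_f$ both are unramified, and the unramified lifts form an irreducible space. The local components of a cuspidal representation are generic. So $\rho_1$ is a regular point, by the vanishing of $H^2(G_{E_w},\ad\rho_1)$ if $w\nmid2$ and by \cite[Thm.~1.2.7]{All16} if $w\mid2$.

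Therefore $\rho|_{G_E}$ is automorphic. By solvable descent $\rho$ is modular, and so it is totally odd.
\end{proof}

\begin{proof}[Proof of Corollary \ref{oddcor}]
Both conclusions can be checked after a twist by a character of odd order and over a finite totally real extension. We replace $F$ by the compositum of $\tilde F$ and a suitable totally real solvable Galois extension of $\QQ$. We may then assume that $F/\QQ$ is Galois, and that $\rhobar$ has non-solvable image and trivial determinant, is trivial above $2$, and is unramified at all finite places.

By (A), $\rhobar$ has a lift with determinant $\eps$ which is crystalline and ordinary with weights $(0,1)$ above $2$. This lift is potentially modular by \cite[Thm.~B]{Tho26}. So it lies in a compatible system over $F$ by \cite[Thm.~1.1]{Die}, and this system is regular, irreducible and totally odd. By \cite[Thm.~5.4.1]{BLGGT} the system becomes automorphic over a totally real field $F'$ which is Galois over $\QQ$ and linearly disjoint from $F(\rhobar)$ over $F$. Then $\rhobar|_{G_{F'}}$ is modular with non-solvable image, and Theorem \ref{main} applies to $\rho|_{G_{F'}}$.
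\end{proof}

\end{document}
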